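\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.0in]{geometry}

\newcommand\R{{\mathbb{R}}}
\newcommand\Z{{\mathbb{Z}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\E{{\mathbf{E}}}
\newcommand\1{{\mathbf{1}}}
\newcommand\CA{{\mathcal A}}
\newcommand\CB{{\mathcal B}}
\newcommand\CC{{\mathcal C}}
\newcommand\CE{{\mathcal E}}
\newcommand\CF{{\mathcal F}}
\newcommand\CG{{\mathcal G}}
\newcommand\CN{{\mathcal N}}
\newcommand\CP{{\mathcal P}}
\newcommand\CQ{{\mathcal Q}}
\newcommand\CR{{\mathcal R}}
\newcommand\ep{{\epsilon}}
\newcommand\Var{\operatorname{Var}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Real roots and multiplicative coefficients]{On the number of real roots of polynomials with random multiplicative coefficients}
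\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A polynomial of degree $n$ with independent random signs as coefficients has about $\frac1{2\pi}\log n$ roots in $[0,1]$. We find the law that replaces this one when the signs are multiplicative. The number of roots in $[0,1]$, divided by $\log n$, still converges in probability, but the limit is random. It is given explicitly by two integrals against a critical multiplicative chaos measure, and its distribution has no atoms. We deduce a limit law for the roots of Fekete polynomials in an initial range.
\end{abstract}

\maketitle

\section{Introduction}

Let $P_n(z)=\sum_{i=1}^n f(i)z^i$, where $f$ is a random multiplicative function. This means that the values $f(p)$ at primes are independent uniform signs, and that $f$ is either completely multiplicative, or multiplicative and supported on squarefree integers. We write $N_nI$ for the number of roots of $P_n$ in $I$, with multiplicity. Implied constants may depend on the law of $f$, and ``w.h.p.'' means with probability tending to one.

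For independent coefficients, the count of real roots goes back to Bloch and P\'olya \cite{BP} and to Littlewood and Offord \cite{LO}. Kac \cite{Kac} found the mean $(\frac2\pi+o(1))\log n$ in the Gaussian case. Erd\H os and Offord \cite{EO} obtained the same asymptotics for random signs, and Ibragimov and Maslova \cite{IM} for all centered laws of finite variance. Maslova \cite{Mas} showed that the count is concentrated. Under a $(2+\ep)$-moment condition, H.~Nguyen, O.~Nguyen and Vu \cite{NNV} proved that the mean is
\begin{equation}\label{kac}
\frac2\pi\log n+O(1),
\end{equation}
and the bounded term was later shown to converge \cite{DNV,LN}. Each of the four intervals cut out by $-1,0,1$ receives about $\frac1{2\pi}\log n$ roots, and this constant does not depend on the coefficient law.

The signs that arise in number theory are multiplicative. The classical example is the Fekete polynomial $Q_D(z)=\sum_{i<|D|}\chi_D(i)z^i$ of a fundamental discriminant $D$. If it has no root in $(0,1)$, then $L(s,\chi_D)$ has no positive zero. Fekete expected no roots for large $|D|$, which P\'olya \cite{Pol} refuted. Baker and Montgomery \cite{BM} showed that for almost all $D$ the number of roots in $(0,1)$ tends to infinity, and they conjectured the order $\log\log|D|$; see also \cite{CGPS}. Klurman, Lamzouri and Munsch \cite{KLM} proved the lower bound
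\[
\gg \frac{\log\log D}{\log\log\log\log D}
\]
for almost all $D>0$, and noted that heuristics based on independent coefficients ignore multiplicativity. The values of $P_n$ on the unit circle were studied in \cite{BNR}. We know of no earlier asymptotic formula for real roots in any of these models.

In this paper we prove such a formula. For an integer $\ell\ge1$ put $y=\exp(e^\ell)$ and
\[
F_y(s)=\prod_{p\le y}\sum_{j\ge0}\frac{f(p^j)}{p^{js}},\qquad
\lambda_\ell(dt)=\sqrt\ell\,e^{-\ell}\,\big|F_y(\tfrac12+it)\Gamma(\tfrac12+it)\big|^2dt .
\]
For a measure $\lambda$ on $\R$ put
\[
\kappa(\lambda)=\frac1\pi\left(\frac{\int t^2\,d\lambda}{\int d\lambda}\right)^{1/2}.
\]

\begin{theorem}\label{thm:main}
The measures $\lambda_\ell$ converge in probability to a random measure $\lambda$, and
\[
\frac{N_n[0,1]}{\log n}\longrightarrow\kappa(\lambda)\quad\text{in probability.}
\]
The limit lies in $(0,\infty)$, and its distribution has no atoms. The same holds for $N_n[-1,0]$, with $F_y$ formed from $(-1)^{i-1}f(i)$.
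\end{theorem}

If $|F_y|$ were constant, the identity $|\Gamma(\frac12+it)|^2=\pi/\cosh\pi t$ would give Kac's constant $\frac1{2\pi}$. For multiplicative coefficients this value, like any other, has probability zero. Thus the order of magnitude in \eqref{kac} survives, while the constant and the concentration do not.

The result can be transferred to quadratic characters.

\begin{theorem}\label{thm:fekete}
Let $D$ be uniform among the fundamental discriminants with $|D|\le X$. Suppose that $x\to\infty$ with $\log x\le(\log X)^{1/150}$. Then
\[
\frac{\#\{\text{roots of }Q_D\text{ in }(0,e^{-1/x}]\}}{\log x}\longrightarrow\kappa(\lambda)\quad\text{in distribution.}
\]
Here $\lambda$ is formed from the completely multiplicative $f$ whose values $f(p)\in\{0,\pm1\}$ are independent and symmetric, with $\P(f(p)=0)=1/(p+1)$.
\end{theorem}

This limit is also positive and has no atoms. So the initial range alone contains more roots than the conjecture in \cite{BM} allows. We do not determine the total number of real roots of $Q_D$, and we do not treat the roots of $P_n$ outside $[-1,1]$.

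Theorem \ref{thm:main} is a consequence of three statements. The first constructs the limit.

\begin{theorem}\label{thm:chaos}
There is a random even measure $\lambda$ such that $\int\varphi\,d\lambda_\ell\to\int\varphi\,d\lambda$ in probability for every continuous $\varphi=O(e^{|t|})$. Almost surely $\int e^{|t|}d\lambda<\infty$, $\lambda(\{0\})=0$, and $\lambda$ has full support. The law of $\kappa(\lambda)$ has no atoms.
\end{theorem}

The second says that the two edges of $[0,1]$ contain few roots.

\begin{lemma}\label{lem:edge}
For $x\ge2$, every series $z+\sum_{i\ge2}a_iz^i$ with $|a_i|\le1$ satisfies
\begin{equation}\label{edge1}
\#\{\text{roots in }[0,e^{-1/x}]\}\ll x\log x.
\end{equation}
Furthermore, w.h.p.,
\begin{equation}\label{edge2}
N_n\big[e^{-(\log n)^2/n},1\big]\ll(\log\log n)^2 .
\end{equation}
\end{lemma}

The third deals with the bulk. We substitute $z=\exp(-e^{-w})$ and set
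\[
G_n(w)=e^{-w/2}\sum_{i\le n}f(i)\exp(-ie^{-w}),\qquad G=G_\infty .
\]
For a large parameter $U$, let $L=\log U$ and $\CR=\{0\le\Re w\le U+1,\ |\Im w|\le\frac12\}$.

\begin{theorem}\label{thm:bulk}
For each $U$, let $\tilde G$ be a random function, defined on any extension of the probability space, which is holomorphic near $\CR$ and real on the real axis. Suppose that $\sup_\CR|\tilde G-G|\le U^{-10}$ w.h.p. Then the number of zeros of $\tilde G$ in $[L/2,U]$, divided by $U$, tends to $\kappa(\lambda)$ in probability.
\end{theorem}

To obtain Theorem \ref{thm:main}, take $U=\log n-2\log\log n$ and $\tilde G=G_n$. On $\CR$ we have $|G_n-G|\ll n\exp(-\frac14\log^2n)$. Lemma \ref{lem:edge}, with $x=\sqrt U$, accounts for the remaining roots.

The proof shows that, given the primes up to a suitable point, $G$ looks locally like a stationary Gaussian process with spectral measure $\lambda$. The Kac--Rice formula then produces $\kappa(\lambda)$. We also have to rule out rare windows that contain many roots.

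Several ideas come from earlier work. The link between multiplicative sums and critical chaos, and the use of barriers and tilting in this setting, are due to Harper \cite{H1}; see \cite{H3,AGH} for recent work on moments. For Steinhaus functions, Saksman and Webb \cite{SW} constructed the critical measure, and Gorodetsky and Wong \cite{GW} proved a mixed Gaussian limit law for partial sums. Our construction of $\lambda$ follows the truncated moment method for critical branching walks and Gaussian chaos \cite{AS,BMa,DRSV}. Passing to characters through sums over primes is in the spirit of \cite{H2}. Jensen's formula is used as in \cite{LO}, and comparing the roots of two nearby functions is the strategy of \cite{NNV}.

\begin{remark}\label{rem:general}
From now on we work in a wider class. There are $\theta\in\{0,1\}$ and a set $\CP$ of primes with $\sum_{p\notin\CP}p^{-1/3}<\infty$. The function $f$ is multiplicative with values in $[-1,1]$. For $p\in\CP$, the $f(p)$ are independent uniform signs, and $f(p^j)=\theta f(p)^j$ for $j\ge2$. The values at powers of the other primes are deterministic.

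Conditioning on $f(2)$ puts $(-1)^{i-1}f(i)$ in this class, which reduces $[-1,0]$ to $[0,1]$. Conditioning on $\{p:f(p)=0\}$ does the same for the function in Theorem \ref{thm:fekete}.
\end{remark}

\section{Size of the Euler product on the critical line}

\subsection{Preliminaries}
Throughout, $\alpha=1/10$. Put
\[
S_k(t)=\sum_{p\in\CP,\ \log p\le e^k}\frac{f(p)\cos(t\log p)}{\sqrt p},\qquad Y_k=S_k-S_{k-1}.
\]
The prime number theorem and partial summation give
\begin{equation}\label{pnt}
\sum_{p\in\CP,\ e^{k-1}<\log p\le e^k}p^{-1-i\tau}=
\begin{cases}1+O(e^{-k}),&\tau=0,\\ O\big((|\tau|+|\tau|^{-1})e^{-k}\big),&\tau\ne0.\end{cases}
\end{equation}
For $j\ge1$ let $T_j=\{t:j-1\le|\log|t||<j\}$. If $t\in T_j$ and $k>j$, then $\Var Y_k(t)=\frac12+O(e^{j-k})$.

In the logarithms of the Euler factors at $p\in\CP$, the quadratic terms are $(\theta-\frac12)p^{-2s}$ and the higher terms are absolutely summable. Hence
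\begin{equation}\label{b}
|F_y(\tfrac12+it)|^2=b_\ell(t)e^{2S_\ell(t)},\qquad b_\ell(t)\ll e^{\min(j,\ell)}\quad(t\in T_j).
\end{equation}
By \eqref{pnt}, $b_\ell$ converges locally uniformly on $\R\setminus\{0\}$ to a continuous function $b$. The zeros of $b$ are isolated, since they can only come from the factors at $2$ and $3$.

\begin{lemma}\label{lem:max}
Let $Y(t)$ be the part of $S_k(t)$ coming from any fixed set of primes. Suppose that $\Var Y\le v$ on an interval $I$. For $0<\beta\le2$, with an absolute implied constant,
\[
\E\sup_Ie^{\beta Y}\ll(1+e^k|I|)e^{\beta^2v/2}.
\]
\end{lemma}

\begin{proof}
Bound the supremum by $e^{\beta Y(t_0)}+\beta\int_I|Y'|e^{\beta Y}$, where $t_0\in I$. We have $\E e^{\beta Y(t)}\le e^{\beta^2v/2}$. After tilting by $e^{\beta Y(t)}$, the $f(p)$ are still independent and have means $O(p^{-1/2})$. So $Y'(t)$ has mean $O(e^k)$ and variance $O(e^{2k})$ under the tilted law.
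\end{proof}

\subsection{Ballot estimates}
Let $B_s$ be a Brownian motion with variance $s/2$, and let $c_0=2/\sqrt\pi$. Estimates of the following type are classical (see \cite{PP}). We prove the form we need.

\begin{lemma}\label{lem:ballot}
For $h\ge1$ let $q_n^\pm(h)=\P(B_i\le h\pm i^\alpha\text{ for }i=1,\dots,n)$. Then
\[
q^\pm_n(h)\ll h/\sqrt n,\qquad \limsup_{n\to\infty}\big|\sqrt n\,q_n^\pm(h)-c_0h\big|\ll h^{3/5}.
\]
\end{lemma}

\begin{proof}
By monotonicity we may assume that $h$ is large. Fix the sign. Let $\CA_n$ be the event in question, $q_n=\P(\CA_n)$, and $v_n=\E[(h-B_n)\1_{\CA_n}]$. For $m<n$,
\begin{equation}\label{sandwich}
\CA_m\cap\Big\{\sup_{[m,n]}B\le h-n^\alpha\Big\}\subset\CA_n\subset\CA_m\cap\Big\{\sup_{[m,n]}B\le h+2n^\alpha\Big\}.
\end{equation}
The second inclusion holds outside the event that $B$ oscillates by more than $n^\alpha$ on a unit interval in $[0,n]$. That event has probability $O(n^{-10})$.

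Suppose that $B$ starts at distance $x\ge0$ below a flat barrier. It survives until time $T$ with probability at most $c_0x/\sqrt T$, and this is an asymptotic equality as $x/\sqrt T\to0$. By optional stopping, its final distance from the barrier, times the indicator of survival, has mean $x$. Therefore
\[
q_{2m}\ll\frac{|v_m|+m^\alpha q_m}{\sqrt m}+m^{-10},\qquad v_{2m}=v_m+O(m^\alpha q_m+hm^{-4}).
\]
At $m_0=\lceil h\rceil$ we have $v_{m_0}=h+O(1)$. Induction along $m=2^im_0$ gives $q_m\ll h/\sqrt m$ and $v_m=h+O(h^{3/5})$. The first claim follows.

For the second, apply \eqref{sandwich} with $m=2^im_0\in[\sqrt n,2\sqrt n]$. Since $|B_m|\le n^{1/3}$ outside an event of probability $O(n^{-10})$,
\[
\sqrt n\,q_n=(c_0+o(1))\big(v_m+O(n^\alpha q_m)\big)+o(1).
\]
Finally, $n^\alpha q_m\to0$.
\end{proof}

\begin{lemma}\label{lem:tilt}
Let $d\in\{1,2\}$, $h\ge1$, $1\le j\le\ell$ and $0\le\rho\le j$. Suppose that $t_1,\dots,t_d$ satisfy
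\[
\E Y_k(t_a)Y_k(t_b)=\tfrac12\1_{a=b}+O(e^{\rho-k})\qquad(j<k\le\ell).
\]
Given numbers $\beta_a(k)\le h+k^\alpha$, put
\begin{align*}
E_a&=e^{2(S_\ell-S_j)(t_a)-(\ell-j)}\,\1\{(S_k-S_j)(t_a)-(k-j)\le\beta_a(k)\text{ for }j<k\le\ell\},\\
q_a&=\P(B_{k-j}\le\beta_a(k)\text{ for }j<k\le\ell).
\end{align*}
Then
\[
\E\prod_aE_a=\prod_aq_a+O\big(e^{\rho-j}(h+j)^3\ell^{-d/2}\big),\qquad \E\prod_aE_a\ll(h+j)^3\ell^{-d/2}.
\]
\end{lemma}

\begin{proof}
Let $\mu_k$ be the distribution of $(Y_k(t_a)-1)_a$ weighted by $\exp(2\sum_aY_k(t_a)-d)$. Let $\gamma$ be the law $N(0,\frac12I_d)$. With $x_p=p^{-1/2}\sum_a\cos(t_a\log p)$, the mass of $\mu_k$ is $e^{-d}\prod_p\cosh2x_p=1+O(e^{\rho-k})$. Under the tilt the $f(p)$ are independent with means $\tanh2x_p$. So the normalized $\mu_k$ has mean $O(e^{\rho-k})$, covariance $\frac12I_d+O(e^{\rho-k})$, and uniformly subgaussian tails. By the Berry--Esseen theorem in $\R^d$, the distribution functions of $\mu_k$ and $\gamma$ differ by $O(e^{\rho-k})$.

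We replace the $\mu_k$ by $\gamma$ one at a time, starting from $k=\ell$. At step $k$, fix the earlier increments and let $s_a$ be their sum in coordinate $a$. The change is $\int\prod_a\phi_a(z_a)\,d(\mu_k-\gamma)$. Here each $\phi_a$ is nonincreasing, vanishes for large $z$, and by Lemma \ref{lem:ballot} satisfies
\[
0\le\phi_a(z)\ll\frac{h+k+|s_a|+|z|}{\sqrt{\ell-k+1}} .
\]
The function $\phi_a(\max(z,-k))$ is a mixture of indicators of half-lines, with total weight $\phi_a(-k)$. The region $\min_az_a<-k$ is controlled by the subgaussian tails. Hence the change is
\[
\ll e^{\rho-k}(\ell-k+1)^{-d/2}\prod_a(h+k+|s_a|).
\]
The measure of the earlier increments has mass $O(1)$ and gives $s_a$ second moment $O(k^2)$. Summing over $k>j$ and using $\ell\le k(\ell-k+1)$ proves the first claim. The second follows because $q_a\ll(h+j)^{3/2}\ell^{-1/2}$.
\end{proof}

The same tilting and the Berry--Esseen theorem show that, for $t\in T_j$, $j\le k<k'$ and any interval $I$ of length at least $1$,
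\begin{equation}\label{anti}
\E\big[e^{2(S_{k'}-S_k)(t)-(k'-k)};\ (S_{k'}-S_k)(t)\in I\big]\ll|I|/\sqrt{k'-k}.
\end{equation}

\subsection{Convergence on compact sets}

\begin{lemma}\label{lem:compact}
Let $\varphi\ge0$ be continuous, not identically zero, and supported in a compact interval $I\subset(0,\infty)$. Then $\nu_\ell=\sqrt\ell\int\varphi\,e^{2S_\ell-\ell}dt$ converges in probability to a limit which is almost surely finite and positive.
\end{lemma}

\begin{proof}
Constants may depend on $\varphi$. Let $K$ be large, let $\CF_K$ be generated by the $f(p)$ with $\log p\le e^K$, and put $H_k=k-S_k$. Define $\nu_\ell^\pm$ by inserting in the integral the condition
\[
S_k(t)\le k\pm k^\alpha\quad\text{for }K\le k\le\ell .
\]
Then $\nu_\ell^-\le\nu_\ell^+\le\nu_\ell$. Lemma \ref{lem:max}, with $\beta=2$ and $v=k/2+O(1)$, gives
\begin{equation}\label{c1}
\P(\nu_\ell^+\ne\nu_\ell)\ll\sum_{k\ge K}e^{-2k^\alpha}.
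\end{equation}

{\bf The conditional mean.} Apply Lemma \ref{lem:tilt} with $d=1$, $\rho=0$, $j=K$ and $\beta(k)=H_K(t)\pm k^\alpha$. Its error term contributes $O(K^3e^{-K})$ in expectation.

If $H_K(t)\ge K^{2\alpha}$, the Gaussian probability lies between $q^-_{\ell-K}(H_K-K^\alpha)$ and $q^+_{\ell-K}(H_K+K^\alpha)$. Lemma \ref{lem:ballot} evaluates both. The other points that contribute have $|H_K|\le K^{2\alpha}$. By Lemma \ref{lem:ballot} and \eqref{anti}, their contribution has expectation $O(K^{4\alpha-1/2})$. So if
\[
W_K=c_0\int\varphi\,H_K\1\{H_K\ge K^{2\alpha}\}\,e^{2S_K-K}dt,
\]
then
\begin{equation}\label{c2}
\limsup_{\ell\to\infty}\big|\E[\nu_\ell^\pm\mid\CF_K]-W_K\big|\le\ep_KW_K+\Delta_K,
\end{equation}
where $\ep_K\to0$ is deterministic, $\Delta_K\ge0$ and $\E\Delta_K\to0$.

{\bf The conditional variance.} For $t,t'\in I$, let $\rho$ be $\lceil-\log|t-t'|\rceil$ truncated to $[0,\ell]$, and let $j=\max(\rho,K)$. For fixed $t$, the points $t'$ with a given $\rho$ have measure $O(e^{-\rho})$. Put
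\[
A(t)=(j+|H_j(t)|)^6\,e^{2S_j(t)-j}\,\1\{H_j(t)\ge j^\alpha\}.
\]
The contribution of the pair $(t,t')$ to $\E\Var(\nu^-_\ell\mid\CF_K)$ is at most $Ce^{\rho-j}\,\E A(t)A(t')$. For $\rho\le K$ this follows from the first claim of Lemma \ref{lem:tilt}, used with $d=1$ and $d=2$, because the main terms cancel. For $\rho>K$, bound the covariance by the mean of the product, condition on $\CF_j$, and use the second claim.

Now $A(t')\ll j^6e^{j-2j^\alpha}$ always, while $\E A(t)\ll j^6$. Hence
\begin{equation}\label{c3}
\E\Var(\nu^-_\ell\mid\CF_K)\ll\sum_{\rho\ge0}\max(\rho,K)^{12}e^{-2\max(\rho,K)^\alpha},
\end{equation}
which tends to $0$ as $K\to\infty$.

{\bf Conclusion.} Apply Markov's inequality to $\nu_\ell^+-\nu_\ell^-$ and Chebyshev's inequality to $\nu_\ell^-$, both conditionally on $\CF_K$. By \eqref{c1}--\eqref{c3}, for every $\ep>0$ there is a $K$ such that, for all large $\ell$,
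\[
\P\big(|\nu_\ell-W_K|>\ep(1+W_K)\big)<\ep .
\]
Thus $\log(1+\nu_\ell)$ is Cauchy in probability.

The central limit theorem under the tilt gives $\E W_K\gg\sqrt K$. So for one large $K$, the variables $\nu_\ell^-$ eventually have means at least $1$ and bounded second moments. By the Paley--Zygmund inequality, the limit of $\nu_\ell$ is positive with positive probability. Changing finitely many $f(p)$ changes $\nu_\ell$ by a factor bounded above and below. Positivity is therefore a tail event, and has probability one.
\end{proof}

\subsection{Truncation}
Given $U$, we fix for the rest of the paper
\[
\ell=\lfloor L-6\log L\rfloor,\qquad y=\exp(e^\ell),\qquad y_1=\exp(e^{\lceil L\rceil+1}),\qquad\Omega=e^\ell/\sqrt\ell .
\]
Then $\log y\asymp U/L^6$, and $\ell$ runs through all large integers as $U\to\infty$. Define $Z$ by
\begin{equation}\label{factor}
F_{y_1}(s)=F_y(s)\,Z(s)\prod_{p\in\CP,\ y<p\le y_1}\big(1+f(p)p^{-s}\big).
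\end{equation}
The factor of $Z$ at $p\in\CP$ is $(1-p^{-2s})^{-\theta}$, so $Z$ is deterministic. On the critical line $Z\ll L^6$. By \eqref{pnt}, $Z(\frac12+it)=1+O(e^{j-\ell})$ for $t\in T_j$ with $j\le\ell$.

Write $\hat h(t)=\int h(v)e^{-itv}dv$, and define real functions $g_0,g,g_1$ by
\begin{gather*}
\hat g_0(t)=F_y(\tfrac12+it)\Gamma(\tfrac12+it),\qquad \hat g(t)=Z(\tfrac12+it)\,\hat g_0(t),\\
\hat g_1(t)=\hat g_0(t)\,\1\{1/L\le|t|\le\log L,\ S_\ell(t)\le\ell-\ell^\alpha\}.
\end{gather*}
By \eqref{b},
\begin{equation}\label{flat}
\sup|\hat g_1|\ll e^\ell\exp(-L^\alpha/2).
\end{equation}

\begin{lemma}\label{lem:trunc}
For every $\ep>0$ there is an event $\CG$ of probability at least $1-\ep$ such that
\begin{equation}\label{density}
\E\big[\1_\CG\,(|\hat g_0(t)|^2+|\hat g(t)|^2)\big]\ll_\ep\Omega\,|t|^{-3/4}e^{-2|t|}.
\end{equation}
Furthermore, w.h.p.,
\begin{equation}\label{approx}
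\int\big(|\hat g-\hat g_1|^2+|\hat g_0-\hat g_1|^2\big)e^{|t|}dt\le\Omega L^{-1/5},\qquad
\int_{|v|>U/L^4}\big(g_0^2+g_0'^2\big)dv\le1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $A$ be large, and let $\CG$ be the event that all of the following hold:
\begin{itemize}
\item $(S_k-S_j)(t)\le k-j+k^\alpha+Aj$ for all $k>j\ge1$ and $t\in T_j$;
\item $S_j(t)\le A+j/4$ for all $j\ge1$ and $|t|\le e^{1-j}$;
\item $S_k(t)\le A+|t|/4$ for all $|t|\ge1$ and $k\le1+\log|t|$.
\end{itemize}
We apply Lemma \ref{lem:max} with $\beta=2,\frac14,2$ respectively. The first condition fails for a given pair $(j,k)$ with probability $O(e^{2j-2Aj-2k^\alpha})$. The second fails for a given $j$ with probability $O(e^{-A/4-j/32})$. The third fails on $[m,m+1]$ with probability $O(m^3e^{-2A-m/2})$. So $\P(\CG)\ge1-\ep$ for large $A$.

Let $t\in T_j$ with $j\le\ell$. By Lemma \ref{lem:tilt} with $\rho=j$,
\[
\E\big[\1_\CG\, e^{2(S_\ell-S_j)(t)}\big]\ll_A j^3e^{-j}\Omega .
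\]
On $\CG$ we have $e^{2S_j(t)}\ll_A|t|^{-1/2}+e^{|t|/2}$. Together with \eqref{b} and $|\Gamma(\frac12+it)|^2\ll e^{-\pi|t|}$, this gives \eqref{density}. For $j>\ell$, the bound follows directly from \eqref{b}, $Z\ll L^6$, and the last two conditions applied to $S_\ell$.

Next suppose that $t\in T_j$, $1/L\le|t|\le\log L$ and $S_\ell(t)>\ell-\ell^\alpha$. On $\CG$ this forces $|(S_\ell-S_j)(t)-(\ell-j)|\le2\ell^\alpha$ for large $U$. Use Lemma \ref{lem:tilt} up to level $\lfloor\ell/2\rfloor$, and \eqref{anti} for the remaining levels. On this event the bound \eqref{density} improves by a factor $\ell^{\alpha-1/2}$. By \eqref{density}, the ranges $|t|<1/L$ and $|t|>\log L$ contribute $O_A(\Omega L^{-1/4})$. Hence the first integral in \eqref{approx} has mean $O_A(\Omega L^{-1/4})$ on $\CG$, and Markov's inequality applies.

Finally, $\E|F_y(s)|^2\le U^{O(1)}$ on the lines $\Re s=\frac12\pm1/\log y$. By Plancherel's theorem on these lines, $\int e^{2|v|/\log y}(g_0^2+g_0'^2)\,dv$ has mean $e^{O(L)}$. Since $U/(L^4\log y)\ge L^2$, the second bound in \eqref{approx} follows.
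\end{proof}

\subsection{Proof of Theorem \ref{thm:chaos}}
Apply Lemma \ref{lem:compact} to a countable dense family of test functions. We find that $\sqrt\ell\,e^{2S_\ell-\ell}dt$ converges vaguely on $\R\setminus\{0\}$, in probability, to an even measure $\nu$ of full support. Put $\lambda=|\Gamma(\frac12+it)|^2\,b\,\nu$, with no mass at $0$. By \eqref{density}, on $\CG$ the integral of $e^{|t|}d\lambda_\ell$ over $|t|\notin[\delta,1/\delta]$ has mean $O_\ep(\delta^{1/4})$. This proves everything except the last assertion.

Fix $c>0$. Let $\varphi(t)=t^2-\pi^2c^2$ and $\CB=\{\int\varphi\,d\lambda=0\}$. We must show that $\P(\CB)=0$. For $p\in\CP$, flipping $f(p)$ preserves probabilities and multiplies $\lambda$ by
\[
w_p(t)=1-4f(p)p^{-1/2}\cos(t\log p)+O(1/p).
\]
The event $\CB$ can be approximated by events depending on finitely many primes. So, as distinct $p,q\to\infty$, flipping one or both of them changes $\CB$ by a set of probability $o(1)$. On $\CB$, outside such a set, we obtain $\int\varphi\,(w_p-1)(w_q-1)\,d\lambda=0$.

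Fix $v>0$. As $x\to\infty$, choose $p,q\in\CP$ with $\log p=x+o(1)$ and $\log q=x+v+o(1)$. Multiplying the last identity by $\sqrt{pq}$ gives
\[
\1_\CB\int\varphi(t)\cos(tx)\cos(t(x+v))\,d\lambda\longrightarrow0\quad\text{in probability.}
\]
The integral is bounded by $\int|\varphi|\,d\lambda$, so we may average over $x\in[0,T]$ and let $T\to\infty$. As $\lambda(\{0\})=0$, this yields $\int\varphi(t)\cos(tv)\,d\lambda=0$ almost surely on $\CB$. Using all rational $v>0$, we conclude that the even measure $\varphi\lambda$ vanishes almost surely on $\CB$. Since $\lambda$ has full support, $\P(\CB)=0$. \qed

\section{Gaussian behavior very close to 1}

It suffices to prove Theorem \ref{thm:bulk} along a subsequence of any given sequence $U\to\infty$. We choose the subsequence so that, almost surely, \eqref{approx} holds eventually, $\lambda_\ell\to\lambda$ weakly, and $\int e^{|t|}d\lambda_\ell$ stays bounded.

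In this section and the next two, we fix such an outcome and allow constants to depend on it. The symbols $\P_y,\E_y$ denote conditioning on its values $f(p)$, $p\le y$. Thus $g,g_0,g_1$ are deterministic, and their squared $H^1$ norms are $O(\Omega)$. Put
\[
\sigma^2=\frac\Omega{2\pi}\prod_{p\le y}\Big(1-\frac1p\Big)\asymp\frac{\Omega}{\log y}\asymp L^{-1/2}.
\]

Let $\CN$ be the set of squarefree integers $m>1$ whose prime factors all lie in $\CP\cap(y,y_1]$. For a function $h$ write
\[
R_h(w)=\sum_{m\in\CN}\frac{f(m)}{\sqrt m}\,h(w-\log m),\qquad R=R_{g_1}.
\]
The function $\psi(v)=\exp(-v/2-e^{-v})$ has $\hat\psi(t)=\Gamma(\frac12+it)$, and $G(w)=\sum_if(i)i^{-1/2}\psi(w-\log i)$. The terms with $i>y_1$ are negligible on $\CR$. So \eqref{factor} gives
\begin{equation}\label{split}
G=g+R_g+O(e^{-U})\quad\text{on }\CR .
\end{equation}

We use two standard sieve estimates \cite[Chapter III.6]{Ten}. The number of integers up to $x$ with no prime factor at most $y$ is $O(x/\log y)$ for $x\ge y$. It equals $(1+O(1/L))\,x\prod_{p\le y}(1-1/p)$ when $\log x\ge L^2\log y$. For $x\le y_1$, all but $O(xy^{-1/2})$ of these integers belong to $\CN$. The first estimate and Mertens' theorem give
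\begin{equation}\label{sieve}
\sup_v\sum_{m\in\CN,\ v\le\log m\le v+1}\frac1m\ll\frac1{\log y},\qquad\sum_{m\in\CN}\frac1m\ll L^6 .
\end{equation}
Since $\sum_{i\in\Z}\sup_{[i,i+1]}|h|^2\ll\|h\|_{H^1}^2$, it follows that
\begin{equation}\label{H1}
\E_y|R_h(u)|^2=\sum_{m\in\CN}\frac{|h(u-\log m)|^2}m\ll\frac{\|h\|_{H^1}^2}{\log y}.
\end{equation}

Let $\Lambda=\frac15\Z$, $M(u)=\max_{|w-u|\le1/4}|G(w)|$, and $C(u,u')=\E_yR(u)R(u')$.

\begin{lemma}\label{lem:second}
For $0\le u\le U+1$,
\begin{equation}\label{GR}
\E_y|G(u)-R(u)|^2\ll\sigma^2L^{-1/5}+g(u)^2 .
\end{equation}
The integral of $g^2$, and its sum over any translate of $\Lambda$, are $O(\sigma^2U/L^6)$. Next,
\begin{equation}\label{Msum}
\sum_{u\in\Lambda\cap[1,U]}\E_yM(u)^2\ll\sigma^2U .
\end{equation}
Finally, for $u,u'\in[U/L^3,U+1]$,
\begin{equation}\label{cov}
C(u,u')=\sigma^2\Big(\int\cos(t(u-u'))\,d\lambda_\ell+O(L^{-1/10})\Big),
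\end{equation}
and $C(u,u')\ll\sigma^2L^{-1/10}$ if in addition $|u-u'|>2U/L^4$.
\end{lemma}

\begin{proof}
The bound \eqref{GR} follows from \eqref{split}, \eqref{approx}, and \eqref{H1} with $h=g-g_1$. The statement about $g^2$ holds because $\|g\|_{H^1}^2\ll\Omega$.

For $|v|\le\frac12$ we have $\|g(\cdot+iv)\|_2^2\ll\int|\hat g|^2e^{|t|}dt\ll\Omega$. So \eqref{split} and \eqref{sieve} give $\E_y\int_0^{U+1}|G(u+iv)|^2du\ll\sigma^2U$. Integrating over $v$ and using the subharmonicity of $|G|^2$ proves \eqref{Msum}.

In the sum $C(u,u')=\sum_{m\in\CN}m^{-1}g_1(u-\log m)g_1(u'-\log m)$, replace $g_1$ by $g_0$ and discard the terms with $|u-\log m|>U/L^4+2$. By \eqref{approx}, \eqref{sieve} and Cauchy--Schwarz, this costs $O(\sigma^2L^{-1/10})$. The remaining terms have $L^2\log y\le\log m\le\log y_1$. Partial summation with the second sieve estimate gives
\[
C(u,u')=\prod_{p\le y}\Big(1-\frac1p\Big)\int g_0(v)g_0(v+u'-u)\,dv+O(\sigma^2L^{-1/10}).
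\]
By Plancherel's theorem this is \eqref{cov}. If $|u-u'|>2U/L^4$, the last integral is $O(\Omega^{1/2})$ by \eqref{approx}.
\end{proof}

The next lemma is where \eqref{flat} is used.

\begin{lemma}\label{lem:wick}
For each fixed $k$, uniformly in $u_1,\dots,u_k\in\R$,
\[
\E_y\prod_{i=1}^kR(u_i)=\sum_{\text{pairings}}\ \prod_{\{i,j\}}C(u_i,u_j)+O_k(\sigma^k/L).
\]
\end{lemma}

\begin{proof}
Expand the product. Only tuples $m_1,\dots,m_k\in\CN$ whose product is a square contribute. For $S\subset\{1,\dots,k\}$ of positive even size, let $d_S$ be the product of the primes that divide exactly those $m_i$ with $i\in S$. The tuple has weight $\prod_Sd_S^{-|S|/2}$.

We have $\sup|g_1|\le U^{O(1)}$ and $\sum_{p>y}p^{-2}\le1/y$. Hence the terms in which $d_S>1$ for some $|S|\ge4$ contribute at most $U^{O_k(1)}/y$. At the same cost we may drop the condition that the $d_{\{i,j\}}$ be pairwise coprime.

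What remains is a sum over graphs on $\{1,\dots,k\}$ without isolated vertices. Each edge $e$ carries a variable $d_e\in\CN$, and the graph contributes
\[
\sum_{(d_e)}\prod_i\mathsf T_i,\qquad \mathsf T_i=g_1\Big(u_i-\sum_{e\ni i}\log d_e\Big)\prod_{e\ni i}d_e^{-1/2}.
\]
The perfect matchings give the main term.

Any other graph has a vertex $i_0$ with two distinct neighbors. Order the vertices so that one of these neighbors precedes $i_0$ and the other follows it. View $\mathsf T_i$ as a matrix from the variables on edges to earlier vertices to the variables on edges to later ones. The sum is the composition of these matrices, each tensored with an identity. It is therefore bounded by the product of their operator norms.

For a nonempty set of edges, the measure $\sum_{(d_e)}(\prod d_e)^{-1}\delta_{\sum\log d_e}$ gives mass at most $L^{O_k(1)}/\log y$ to each unit interval, by \eqref{sieve}. As in \eqref{H1}, every $\mathsf T_i$ has Hilbert--Schmidt norm at most $L^{O_k(1)}$.

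For $\mathsf T_{i_0}$, take unit vectors $(x_a)$ and $(x'_{a'})$, indexed by the two groups of variables. Put $X(t)=\sum_ax_a|a|^{-1/2-it}$, where $|a|$ is the product of the entries of $a$, and define $X'$ in the same way. Fourier inversion bounds the bilinear form by
\[
\sup|\hat g_1|\int_{|t|\le\log L}|X(t)X'(t)|\,dt .
\]
On each unit interval $I$, Gallagher's inequality and Cauchy--Schwarz give
\[
\int_I|X|^2\ll\sum_{j\in\Z}\Big(\sum_{j\le\log|a|<j+1}\frac{|x_a|}{\sqrt{|a|}}\Big)^2\ll\frac{L^{O_k(1)}}{\log y},
\]
and likewise for $X'$. By \eqref{flat}, $\|\mathsf T_{i_0}\|\ll L^{O_k(1)}\exp(-L^\alpha/2)$. So the graph contributes less than any fixed negative power of $L$.
\end{proof}

\section{Non-existence of clusters of roots}

\subsection{Preliminaries}
The following crude estimate involves no conditioning. Let $M_n(u)=\max_{|w-u|\le1/4}|G_n(w)|$.

\begin{lemma}\label{lem:crude}
For $n\le\infty$ and $2\le u\le\log n$,
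\[
\P\big(|G_n(u)|<u^{-4}\ \text{ or }\ M_n(u)>u^2\big)\ll u^{-3}.
\]
\end{lemma}

\begin{proof}
If $x\ge1$ and $|c_i|\le e^{-i/x}$, then
\begin{equation}\label{L2}
\E\Big|\sum_if(i)c_i\Big|^2\ll x\log2x .
\end{equation}
To see this, group the terms by the part $d$ of $i$ made of primes outside $\CP$. Within a group, two terms are orthogonal unless the product of their indices is a square. So the group has second moment at most $\sum_{s\ge1}(\sum_{m\ge1}e^{-dsm^2/x})^2\ll(x/d)\log2x$. Minkowski's inequality and $\sum d^{-1/2}<\infty$ give \eqref{L2}. By subharmonicity $\E M_n(u)^2\ll u$, which handles $M_n$.

Now let $x=e^u$, which we may assume to be large. Put $\CQ=\CP\cap(x,2x]$ if $2x\le n$, and $\CQ=\CP\cap(n/2,n]$ otherwise. Then $|\CQ|\gg x/u$. The terms of $\sqrt x\,G_n(u)$ with $i>x^2/4$ sum to $O(1)$. Given the primes outside $\CQ$, the other terms form an affine function of $(f(p))_{p\in\CQ}$. Each coefficient has modulus at least $e^{-2}(1-\frac1{e-1})>0$. By the Erd\H os--Littlewood--Offord inequality,
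\[
\P(|G_n(u)|<u^{-4})\ll(1+\sqrt x\,u^{-4})\sqrt{u/x}\ll u^{-3}.\qedhere
\]
\end{proof}

Let $\CC$ be the event that $|G(u)|\ge u^{-4}$ and $M(u)\le u^2$ for all $u\in\Lambda\cap[L/2-1,U+\frac15]$. By Lemma \ref{lem:crude}, $\P(\CC)\to1$. Replacing $\tilde G$ by $G$ on an event of probability $o(1)$, we may assume that $|\tilde G-G|\le U^{-10}$ on $\CR$ always.

For $u\in\Lambda$, let $n(u)$ be the number of zeros of $\tilde G$ in the window $[u-\frac1{10},u+\frac1{10})$. On $\CC$, Jensen's formula gives, for $u$ in the above range,
\begin{equation}\label{jensen}
n(u)\ll\log\frac{4M(u)}{|G(u)|}\ll L .
\end{equation}
This loses a factor $L$, which we now remove. Put $\Lambda'=\Lambda\cap[U/L^2,U]$.

\subsection{Small ball estimate}

\begin{lemma}\label{lem:cluster}
There is an event $\CE$ with $\P_y(\CE)\to1$ such that
\[
\E_y\Big[\1_{\CC\cap\CE}\sum_{u\in\Lambda'}n(u)^2\Big]\ll U .
\]
\end{lemma}

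\begin{proof}
Consider the $O(\log L)$ numbers $V=2^{-i}U$ with $i\ge0$ and $V\ge U/(5L^2)$. By Lemmas \ref{lem:second} and \ref{lem:wick}, the integral $\int_{V/2}^VR^2$ has mean $(\frac12\lambda(\R)+o(1))\sigma^2V$ and variance $O(\sigma^4V^2L^{-1/5})$. By \eqref{GR}, $\int_{V/2}^V(G-R)^2$ has mean $O(\sigma^2VL^{-1/5})$. So, for a small $c>0$, the event
\[
\CE=\Big\{\int_{V/2}^VG^2\ge c\,\sigma^2V\ \text{ for all these }V\Big\}
\]
satisfies $\P_y(\CE^c)\ll L^{-1/5}\log L$.

Fix $u\in\Lambda'$ and let $\CQ=\{p\in\CP:0.6u<\log p\le u\}$. All these primes exceed $y$. The terms of $G(u)$ with $i>e^{1.1u}$ sum to $O(e^{-u})$. Every other index has at most one prime factor in $\CQ$, counted with multiplicity. Thus
\[
G(u)=a_0+\sum_{p\in\CQ}f(p)a_p+O(e^{-u}),\qquad a_p=\frac{G(u-\log p)+O(e^{-u})}{\sqrt p},
\]
where $a_0$ and the $a_p$ depend only on primes outside $\CQ$. Since $|G(v)|\le e^{v/2}$ for real $v$, we always have $\max_p|a_p|\ll e^{-u/10}$.

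On $\CC$ we have $|G|+|G'|\ll U^2$ on $[0,U]$. Hence on $\CC\cap\CE$ the prime number theorem gives
\[
\tau^2:=\sum_{p\in\CQ}a_p^2=\int_0^{0.4u}\frac{G(v)^2}{u-v}\,dv+O(1/U)\ge c'\sigma^2 .
\]
The variable $\tau$ does not depend on the primes in $\CQ$. Applying the Berry--Esseen theorem to these primes, we obtain
\[
\P_y\big(|G(u)|\le\sigma e^{-s},\ \tau^2\ge c'\sigma^2\big)\ll e^{-s}\qquad(0\le s\le5L).
\]
On $\CC$ we have $\log^+(\sigma/|G(u)|)\le5L$. So this quantity has bounded second moment on $\CC\cap\CE$. By \eqref{jensen},
\[
n(u)^2\ll1+M(u)^2/\sigma^2+\big(\log^+(\sigma/|G(u)|)\big)^2 .
\]
Summing over $u$ and using \eqref{Msum} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:bulk}}

Let $\Xi$ be the centered stationary Gaussian process with covariance $\int\cos(tv)\,d\lambda$. It extends holomorphically to the strip $|\Im w|<\frac12$. Almost surely its real zeros are simple and avoid $\pm\frac1{10}$. By the Kac--Rice formula, the number $n_\Xi$ of its zeros in $[-\frac1{10},\frac1{10})$ has mean $\kappa(\lambda)/5$.

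Choose $u,u'$ independently and uniformly from $\Lambda'$. We claim that under $\P_y$ the pair
\[
\big(\tilde G(u+\cdot)/\sigma,\ \tilde G(u'+\cdot)/\sigma\big)
\]
converges in law, locally uniformly on the disc $|w|<\frac14$, to two independent copies of $\Xi$.

Tightness follows from \eqref{Msum} and Montel's theorem. A holomorphic function is determined by its values on the real axis, so it remains to check the joint law at finitely many real points. By \eqref{GR}, we may replace $\tilde G$ by $R$ there. Since $|u-u'|>3U/L^4$ w.h.p., Lemmas \ref{lem:second} and \ref{lem:wick} show that all moments converge to the required Gaussian moments. This proves the claim.

By Hurwitz's theorem, $(n(u),n(u'))$ converges in law to two independent copies of $n_\Xi$. Computing the first two moments, we find that for each fixed $K$,
\[
\frac1{|\Lambda'|}\sum_{u\in\Lambda'}\min(n(u),K)\longrightarrow\E\min(n_\Xi,K)\quad\text{in }\P_y\text{-probability.}
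\]
By Lemma \ref{lem:cluster}, removing the truncation changes the left side by $O(1/K)$ in mean on $\CC\cap\CE$. By \eqref{jensen}, the remaining windows that meet $[L/2,U]$ contain $O(U/L)$ zeros on $\CC$, and the window containing $U$ has $O(L)$. Also $|\Lambda'|\sim5U$ and $\kappa(\lambda_\ell)\to\kappa(\lambda)$. Letting $K\to\infty$, we conclude that for every $\ep>0$,
\[
\P_y\Big(\CC\cap\Big\{\Big|\frac{\#\{\text{zeros of }\tilde G\text{ in }[L/2,U]\}}U-\kappa(\lambda_\ell)\Big|>\ep\Big\}\Big)\longrightarrow0 .
\]
This holds for almost every outcome. Taking expectations, and using $\P(\CC)\to1$ and Theorem \ref{thm:chaos}, proves the theorem. \qed

\section{Proof of Theorem \ref{thm:fekete}}

Let $U=\log x$, and let $f$ be as in the theorem. For $a\in\{\chi_D,f\}$, write $G^a$ for the function $G$ formed from $a$. Since $\sum_i\chi_D(i)z^i=Q_D(z)/(1-z^{|D|})$, the roots to be counted correspond to the real zeros of $G^{\chi_D}$ up to $U$. By \eqref{edge1} and Theorem \ref{thm:bulk}, it is enough to couple $D$ and $f$ so that
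\begin{equation}\label{couple}
\sup_\CR|G^{\chi_D}-G^f|\le U^{-10}\quad\text{w.h.p.}
\end{equation}
The only input about characters is the orthogonality relation
\begin{equation}\label{orth}
|\E\chi_D(m)-\E f(m)|\ll X^{-1/4}\qquad(m\le X^{1/2}),
\end{equation}
for which see \cite[Lemma 4.1]{GS} and \cite[Section 3]{KLM}.

\subsection{Reduction to finitely many sums}
Put
\[
\Phi_a(t)=\sum_{p^j\le y_1}\frac{a(p^j)}{j\,p^{j(1/2+it)}} .
\]
The Dirichlet coefficients of $e^{\Phi_a}$ are bounded by $1$ and agree with $a$ up to $y_1$. Hence on $\CR$,
\[
G^a(w)=\frac1{2\pi}\int e^{\Phi_a(t)}\,\Gamma(\tfrac12+it)\,e^{itw}dt+O(e^{-U}).
\]
By \eqref{orth}, $\E|\Phi_a^{(i)}(t)|^2\ll U^{2i+1}$ for $i=0,1,2$ and for both choices of $a$. We apply the Sobolev and Chebyshev inequalities on unit intervals. This shows that, w.h.p., $|\Phi_a(t)|\le|t|/2$ for $|t|\ge U^4$ and $|\Phi_a'(t)|\le U^5$ for $|t|\le U^4$. In particular, the range $|t|\ge U^4$ contributes $O(e^{-U})$ to the integral.

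The higher prime powers contribute at most $L/2+O(1)$ to $\Phi_f$. So Lemma \ref{lem:max}, with $\beta=2$, gives $|e^{\Phi_f(t)}|\le U^5$ for $|t|\le U^4$, w.h.p.

Let $V_a\in\R^d$ list the real and imaginary parts of $\Phi_a$ on a net of spacing $U^{-22}$ in $[-U^4,U^4]$. Thus $d\ll U^{26}$. By the preceding bounds, \eqref{couple} holds under any coupling in which $\|V_{\chi_D}-V_f\|_\infty\le2U^{-17}$ w.h.p.

\subsection{The coupling}
Let $\eta$ be an independent random vector in $\R^d$ with characteristic function $\prod_i(1-|\xi_i|/U^{44})_+$. Its coordinates satisfy $\P(|\eta_i|>s)\ll U^{-44}/s$, so $\|\eta\|_\infty\le U^{-17}$ w.h.p. It therefore suffices to show that the laws of $V_{\chi_D}+\eta$ and $V_f+\eta$ have total variation distance $o(1)$.

Let $\|\xi\|_\infty\le U^{44}$ and $k=2\lceil U^{144}\rceil$. Then $\xi\cdot V_a=\sum_mc_ma(m)$, where $m\le y_1$ runs over prime powers and $c_m\ll U^{70}m^{-1/2}$. Khintchine's inequality gives $\|\xi\cdot V_f\|_k\le U^{71}\sqrt k$. Hence $\E(\xi\cdot V_f)^k/k!\le e^{-k}$.

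Since $U\le(\log X)^{1/150}$, we have $y_1^k=X^{o(1)}$. By \eqref{orth}, the first $k$ moments of $\xi\cdot V_{\chi_D}$ and $\xi\cdot V_f$ agree up to $O(X^{-1/5})$. Taylor's formula now gives
\[
\big|\E e^{i\xi\cdot V_{\chi_D}}-\E e^{i\xi\cdot V_f}\big|\ll e^{-k}.
\]
By Fourier inversion, the densities of $V_{\chi_D}+\eta$ and $V_f+\eta$ differ everywhere by $O(U^{44d}e^{-k})$. By Chebyshev's inequality, both vectors lie in $[-2U^{14},2U^{14}]^d$ w.h.p. The total variation distance is thus at most $o(1)+e^{O(dL)-k}=o(1)$. \qed

\section{Proof of Lemma \ref{lem:edge}}

\subsection{Justification of \eqref{edge1}}
After division by $z$, the series equals $1$ at the origin and is $O(x)$ on the circle $|z|=e^{-1/(2x)}$. By Jensen's formula, it has $O(x\log x)$ zeros in $|z|\le e^{-1/x}$.

\subsection{Justification of \eqref{edge2}}
Apply Lemma \ref{lem:crude} at the $O(\log\log n)$ points of $\Lambda$ in $[\log n-2\log\log n-1,\log n]$. By Jensen's formula, w.h.p.\ each of the corresponding windows contains $O(\log\log n)$ zeros of $G_n$. This leaves only the roots of $P_n$ in $[1-2/n,1]$.

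These roots lie within $2/n$ of $z_0=e^{-1/n}$. Lemma \ref{lem:crude}, with $u=\log n$, gives $|P_n(z_0)|\ge\sqrt n\,(\log n)^{-4}$ w.h.p. By \eqref{L2} and subharmonicity, w.h.p.\ $|P_n|\le\sqrt n\,(\log n)^2$ on the disc $|z-z_0|\le4/n$. Jensen's formula bounds the number of these roots by $O(\log\log n)$. \qed

\begin{thebibliography}{99}

\bibitem{AS} E. A\"id\'ekon and Z. Shi, The Seneta--Heyde scaling for the branching random walk, Ann. Probab. 42 (2014).

\bibitem{AGH} C. Atherfold, M. Gerspach and J. Hamdan, Low moments of sums of extended Rademacher random multiplicative functions, arXiv:2611.05492.

\bibitem{BM} R. C. Baker and H. L. Montgomery, Oscillations of quadratic $L$-functions, in Analytic Number Theory, Progr. Math. 85, Birkh\"auser, 1990.

\bibitem{BNR} J. Benatar, A. Nishry and B. Rodgers, Moments of polynomials with random multiplicative coefficients, Mathematika 68 (2022).

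\bibitem{BP} A. Bloch and G. P\'olya, On the roots of certain algebraic equations, Proc. London Math. Soc. 33 (1932).

\bibitem{BMa} P. Boutaud and P. Maillard, A revisited proof of the Seneta--Heyde norming for branching random walks under optimal assumptions, Electron. J. Probab. 24 (2019).

\bibitem{CGPS} B. Conrey, A. Granville, B. Poonen and K. Soundararajan, Zeros of Fekete polynomials, Ann. Inst. Fourier 50 (2000).

\bibitem{DNV} Y. Do, H. Nguyen and V. Vu, Real roots of random polynomials: expectation and repulsion, Proc. London Math. Soc. 111 (2015).

\bibitem{DRSV} B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas, Renormalization of critical Gaussian multiplicative chaos and KPZ relation, Comm. Math. Phys. 330 (2014).

\bibitem{EO} P. Erd\H os and A. C. Offord, On the number of real roots of a random algebraic equation, Proc. London Math. Soc. 6 (1956).

\bibitem{GW} O. Gorodetsky and M. D. Wong, On the limiting distribution of sums of random multiplicative functions, preprint, 2025.

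\bibitem{GS} A. Granville and K. Soundararajan, The distribution of values of $L(1,\chi_d)$, Geom. Funct. Anal. 13 (2003).

\bibitem{H1} A. J. Harper, Moments of random multiplicative functions, I: Low moments, better than squareroot cancellation, and critical multiplicative chaos, Forum Math. Pi 8 (2020).

\bibitem{H2} A. J. Harper, The typical size of character and zeta sums is $o(\sqrt x)$, preprint, 2023.

\bibitem{H3} A. J. Harper, Lower bounds for low moments of character sums, I: Short sums with general multiplicative weights, arXiv:2607.01184.

\bibitem{IM} I. A. Ibragimov and N. B. Maslova, On the expected number of real zeros of random polynomials I, Theory Probab. Appl. 16 (1971).

\bibitem{Kac} M. Kac, On the average number of real roots of a random algebraic equation, Bull. Amer. Math. Soc. 49 (1943).

\bibitem{KLM} O. Klurman, Y. Lamzouri and M. Munsch, Sign changes of short character sums and real zeros of Fekete polynomials, arXiv:2403.02195.

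\bibitem{LN} P. Lam and O. Nguyen, On the first non-universal term in random polynomial real zeros, arXiv:2509.12170.

\bibitem{LO} J. E. Littlewood and A. C. Offord, On the number of real roots of a random algebraic equation II, Proc. Cambridge Philos. Soc. 35 (1939).

\bibitem{Mas} N. B. Maslova, On the variance of the number of real roots of random polynomials, Theory Probab. Appl. 19 (1974).

\bibitem{NNV} H. Nguyen, O. Nguyen and V. Vu, On the number of real roots of random polynomials, Commun. Contemp. Math. 18 (2016).

\bibitem{PP} R. Pemantle and Y. Peres, Critical random walk in random environment on trees, Ann. Probab. 23 (1995).

\bibitem{Pol} G. P\'olya, Verschiedene Bemerkungen zur Zahlentheorie, Jahresber. Deutsch. Math.-Verein. 28 (1919).

\bibitem{SW} E. Saksman and C. Webb, The Riemann zeta function and Gaussian multiplicative chaos: statistics on the critical line, Ann. Probab. 48 (2020).

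\bibitem{Ten} G. Tenenbaum, Introduction to Analytic and Probabilistic Number Theory, 3rd ed., Amer. Math. Soc., 2015.

\end{thebibliography}

\end{document}
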